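\documentclass[11pt,reqno]{amsart}

\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\vfc}[1]{[#1]^{\rm vir}}
\newcommand{\Ms}{\overline{M}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cA}{\mathscr{A}}
\newcommand{\cH}{\mathscr{H}}
\newcommand{\cT}{\mathscr{T}}
\newcommand{\cU}{\mathscr{U}}
\newcommand{\cY}{\mathscr{Y}}
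\newcommand{\fS}{\mathfrak{S}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\adj}{\operatorname{adj}}

\title{Virtual bend and break in positive genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the virtual class of stable maps to any smooth complex projective variety is supported on curves whose irrational components lie in a subset of dimension at most two modulo rational curves. In positive genus, we prove that the virtual class is annihilated by every holomorphic form of degree at least two.

We deduce a classification of the varieties that are covered by virtual curves of positive genus. The proofs use Costello's pushforward formula, as corrected by Herr and Wise, to pass between birational models of families of curves.
\end{abstract}

\maketitle

\section{Introduction}

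By Mori's bend and break, a curve with too many deformations in a smooth projective variety $X$ forces $X$ to contain rational curves. Gromov--Witten theory replaces deformations by a virtual class, and Koll\'ar and Ruan showed that virtual curves of genus zero pass through a general point exactly when $X$ is uniruled \cite{Kol98,Ruan}. Curves of positive genus pass through every point of every variety. We show that virtual curves of positive genus are nevertheless confined to dimension two, modulo rational curves.

We work over $\CC$. A smooth projective variety is \emph{small} if it is a point, a curve, or a surface with $p_g=0$. An \emph{RC fibration} is a surjective morphism of smooth projective varieties with rationally connected general fiber. A closed subset of $X$ is \emph{thin} if it lies in a finite union of sets
\[
h(\varphi^{-1}(B)),\qquad X\xleftarrow{\ h\ }V\xrightarrow{\ \varphi\ }W\supset B,
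\]
where $h$ is a morphism, $\varphi$ is an RC fibration, $B$ is closed, and either $\dim B\le1$ or $B=W$ is small. A component of a nodal curve is \emph{irrational} if its normalization has positive genus.

\begin{theorem}[Virtual bend and break]\label{thm:support}
Let $X$ be a smooth projective variety. For all $g,n,\beta$ there is a thin subset $T\subset X$ such that
\[
\vfc{\Ms_{g,n}(X,\beta)}\in A_*(\Ms_{g,n}(X,\beta))_\QQ
\]
is represented by a cycle supported on the stable maps that send every irrational component into $T$.
\end{theorem}

\begin{theorem}\label{thm:forms}
Let $X$ be a smooth projective variety and $\sigma\in H^0(X,\Omega^p_X)$ with $p\ge2$. For every $g\ge1$, every $\beta$ and every marking $i$,
\[
\ev_i^*\sigma\cap\vfc{\Ms_{g,n}(X,\beta)}=0\quad\text{in }H_*(\Ms_{g,n}(X,\beta),\CC).
\]
\end{theorem}

Thus Gromov--Witten classes of positive genus do not see the transcendental cohomology of $X$ in degrees at least two, nor the ideal it generates (Corollary~\ref{cor:transcendental}).

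Say that $X$ is \emph{virtually covered by curves of genus $g$} if, for some $\beta$ and some $n\ge1$, the class $\vfc{\Ms_{g,n}(X,\beta)}$ has nonzero restriction to $\ev_1^{-1}(U)$ for every nonempty open $U\subset X$. Here is the analogue in positive genus of the theorem of Koll\'ar and Ruan.

\begin{theorem}\label{thm:cover}
A smooth projective variety $X$ of positive dimension is virtually covered by curves of some positive genus if and only if its maximal rationally connected (MRC) quotient is a point, a curve, or a surface with $p_g=0$. For all other $X$, every descendant invariant of positive genus with a point insertion vanishes.
\end{theorem}

The model for these results is the theory of surfaces, where $p_g>0$ confines virtual curves to a canonical divisor. This is Taubes's ``simple type'' phenomenon \cite{Taubes}. Lee and Parker \cite{LP}, Lee \cite{Lee}, and Kiem and Li \cite{KL} explained it by showing that a holomorphic $2$-form on $X$ localizes the virtual class to the curves tangent to its kernel. That method does not apply to forms of higher degree or to varieties without forms. For a degenerate $2$-form it leaves curves through every point, as on the product of a K3 surface with a curve. When $K_X$ is nef and $\dim X\ge3$, Theorem~\ref{thm:support} is essentially a dimension count, but one blowup destroys that count (Example~\ref{ex:blowup}). Hu, Li and Ruan \cite{HLR} controlled point insertions under blowups in genus zero. The Virasoro constraints, recently announced for all targets by Liu and Wang \cite{LW}, are relations among numerical invariants, and we do not use them. To our knowledge, the three theorems above are new.

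Our method is that of virtual birationality \cite{Costello,HW}. Following Abramovich and Wise \cite{AW}, we take virtual classes relative to the stack of line bundles with sections defined by a normal crossings divisor. We allow the curves to vary over an arbitrary base, which the pushforward formula lets us alter freely. A degeneration of the target, in the spirit of \cite{MP,ACGS}, then splits the virtual class into pieces. One piece lives on a birational model where the dimension count works, and the others are handled by induction.

Section~\ref{sec:thin} gives examples and the properties of thin subsets. Section~\ref{sec:relative} sets up the degeneration, and Section~\ref{sec:proof} proves Theorems~\ref{thm:support} and~\ref{thm:forms}. Section~\ref{sec:applications} contains Theorem~\ref{thm:cover} and other applications. A lemma on Euler classes, needed for loops of rational curves, is in Appendix~\ref{sec:appendix}.

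\section{Thin subsets}\label{sec:thin}

Three examples explain the shape of Theorem~\ref{thm:support}.

\begin{example}\label{ex:surface}
Let $Z$ be a surface with $p_g=0$. A smooth member $\Gamma$ of a sufficiently ample linear system has $H^1(\Gamma,N_{\Gamma/Z})=0$. The moduli space is smooth of the expected dimension at $\Gamma$, and these curves cover $Z$. So surfaces cannot be omitted from the definition of thin subsets.
\end{example}

\begin{example}\label{ex:constant}
Let $\EE$ be the Hodge bundle of a family of nodal curves of genus $g\ge1$, and let $N$ be a bundle of rank $s$ with Chern roots $t_j$. Then
\[
e(\EE^\vee\otimes N)=\prod_{j=1}^s\bigl(t_j^g-\lambda_1t_j^{g-1}+\dots+(-1)^g\lambda_g\bigr).
\]
Mumford's relation $\lambda_g^2=0$ \cite{Mumford} shows that every nonzero term has degree at least $s-1$ in the Chern classes of $N$. If $N$ is pulled back from a smooth projective variety $Z$ of dimension $s$, the Euler class is therefore supported over a closed subset of $Z$ of dimension at most one. For example, virtual curves of positive genus in the fibers of $F\times Z\to Z$ lie over a curve in $Z$.
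\end{example}

\begin{example}\label{ex:blowup}
Let $X$ be the blowup at a point of a variety of dimension $m\ge4$ with ample canonical class. Attaching lines in the exceptional divisor to a curve raises the virtual dimension without bound. Such stable maps pass through every point of $X$, so neither emptiness nor dimension forces any vanishing. The exceptional $\PP^{m-1}$ is thin.
\end{example}

We recall some facts about the MRC fibration $r:X\dashrightarrow Z$, with $Z$ smooth and projective \cite[IV.5]{Kol96}. It restricts to a smooth proper morphism $X^\circ\to Z^\circ$ of dense open subsets. A rational curve that meets a very general fiber lies in that fiber. The variety $Z$ is not uniruled \cite{GHS}, so $K_Z$ is pseudoeffective \cite{BDPP}. We also use the standard fact that holomorphic forms on the source of an RC fibration are pulled back from its base.

\begin{remark}\label{rmk:thin}
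We note what follows directly from the definition.
\begin{itemize}
\item Finite unions and images of thin subsets are thin.
\item The preimage of a thin subset in a projective bundle is thin.
\item If the MRC quotient of $X$ is small, then $X$ is thin and has no holomorphic forms of degree at least two.
\end{itemize}
\end{remark}

\begin{lemma}\label{lem:thin}
If the MRC quotient $Z$ of $X$ is not small, then no thin subset of $X$ meets a very general fiber of $X^\circ\to Z^\circ$.
\end{lemma}

\begin{proof}
Suppose $h(\varphi^{-1}(B))\cap X^\circ$ dominates $Z$. A very general fiber of $\varphi$ is rationally connected, and its image meets a very general fiber of $r$, so it lies in that fiber. Hence $rh=k\varphi$ for a dominant rational map $k:W\dashrightarrow Z$. If $W$ is small, so is $Z$.

Suppose instead that $\dim B\le1$. Resolve $k$ by a sequence $W'\to W$ of blowups with smooth centers, and let $Z_w\subset Z$ be the image of the fiber over $w\in W$. This set is rationally chain connected. It contains $r(h(v))$ whenever $\varphi(v)=w$ and $h(v)\in X^\circ$. The sets $Z_w$ with $w\in B$ therefore cover $Z$. As $Z$ is not uniruled, a set $Z_w$ through a very general point is a single point. Thus $\dim Z\le1$.
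\end{proof}

\section{Virtual classes relative to a divisor}\label{sec:relative}

We write $A_*$ for Chow groups with rational coefficients and $H_*$ for Borel--Moore homology with complex coefficients. We use virtual pullbacks \cite{BF,Manolache} in the generality of \cite{Khan}, which covers both theories and allows any algebraic stack as a base. Virtual pullbacks are functorial. They commute with one another, with proper pushforward, with cap products and with the cycle class map. They take a class supported on a closed substack to a class supported on its preimage.

A \emph{family of curves} is a flat projective family of connected nodal curves, with no stability condition. A \emph{contraction} $c:\widetilde C\to C$ is a morphism of such families with $Rc_*\OO=\OO$.

\subsection{Good pairs}

A \emph{target} is a smooth morphism
\[
Y\to\cT=[\Aff^k/G],
\]
where $Y$ is a smooth quasiprojective variety and $G$ is a diagonalizable group acting through a homomorphism $G\to\Gm^k$. The coordinates cut out smooth divisors $D_1,\dots,D_k\subset Y$ that cross normally. They may be disconnected or empty. Put $\cA=[\Aff^1/\Gm]$. A \emph{pair} $(Y,D)$ is a target with $Y$ projective and $\cT=\cA^k$. For a pair, $T_{Y/\cT}=T_Y(-\log D)$.

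For $I\subset\{1,\dots,k\}$, let $\cT_I\subset\cT$ and $Y_I\subset Y$ be defined by the coordinates in $I$. Let $D_I$ consist of the divisors $D_j\cap Y_I$ with $j\notin I$. Call $I$ \emph{complete} if $Y_I$ is projective and $G\to\Gm^{I^c}$ is surjective. Then every component of $(Y_I,D_I)$ is a pair, and the map
\begin{equation}\label{eq:anchor}
T_{Y/\cT}|_{Y_I}=T_{Y_I/\cT_I}\longrightarrow T_{Y_I}(-\log D_I)
\end{equation}
is surjective. Any set containing a complete set is complete.

A \emph{datum} is a family of curves $C$ over an integral algebraic space $S$ of finite type, together with a morphism $u:C\to\cT$. It is \emph{nondegenerate} if its generic fiber is smooth of positive genus and no coordinate of $\cT$ vanishes identically on $C$. Let $\cH(Y/\cT)$ be the algebraic space over $S$ of lifts $f:C_s\to Y$ of $u$. These are sections of a smooth morphism to $C$, so $R\Gamma(C_s,f^*T_{Y/\cT})$ gives a perfect obstruction theory relative to $S$. The virtual class is the virtual pullback of $[S]$.

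For $M\subset\cH(Y/\cT)$ open and $T\subset Y$ closed, let $M(T)$ be the locus of maps that send every irrational component into $T$. It is closed, because rational curves specialize to unions of rational curves.

\begin{definition}\label{def:good}
An open subspace $M\subset\cH(Y/\cT)$ of finite type is \emph{good} if the following hold.
\begin{enumerate}
\item[(A)] The class $\vfc M\in A_*(M)$ is supported on $M(T)$ for some thin $T\subset Y$.
\item[(B)] If $C$ has positive arithmetic genus, then $\ev_x^*\sigma\cap\vfc M=0$ in $H_*(M)$ for every section $x$ of $C\to S$ and every closed holomorphic form $\sigma$ on $Y$ of degree at least two.
\end{enumerate}
A pair is \emph{good} if every such $M$ is good, for every datum.
\end{definition}

We will prove that all pairs are good. The next two lemmas let us change the base and the target.

\begin{lemma}\label{lem:functorial}
\leavevmode
\begin{enumerate}
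\item If $S'\to S$ is an alteration and $M\times_SS'$ is good, then $M$ is good.
\item Let $\varphi:Y\to Z$ be a morphism of targets over $\cT\to\cU$, and suppose $T_{Y/\cT}\to\varphi^*T_{Z/\cU}$ is surjective. Then $\vfc{\cH(Y/\cT)}$ is a virtual pullback of $\vfc{\cH(Z/\cU)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
An alteration is proper, so the pushforward formula \cite[Theorem~1.1 and Remark~2.6]{HW} applies. It says that $\vfc{M\times_SS'}$ pushes forward to a positive multiple of $\vfc M$. This gives (1).

In (2), the morphism $Y\to Z\times_\cU\cT$ is smooth. The cohomology of its relative tangent bundle is a perfect obstruction theory for $\cH(Y/\cT)\to\cH(Z/\cU)$, compatible with the two given ones. Apply functoriality of virtual pullback.
\end{proof}

\begin{lemma}\label{lem:stack}
Let $\fS$ be an integral algebraic stack, locally of finite type, with a prestable curve $C$ and a morphism $u:C\to\cT$. Suppose the automorphisms of its points act faithfully on $(C,u)$. Let $M$ be a Deligne--Mumford open substack of finite type in the stack of lifts of $u$, whose curve has a relatively ample line bundle.

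Then there is a smooth morphism $S\to\fS$ from an algebraic space of finite type, over which $C$ is projective, with the following property. If $\vfc{M\times_\fS S}$ is supported over a closed substack of $M$, or is annihilated by a cohomology class from $M$, then the same is true of $\vfc M$.
\end{lemma}

\begin{proof}
The stack of relatively ample line bundles $L$ on $C$ is smooth over $\fS$. The morphism $M\to\fS$ lifts to an open substack $\fS'$ of it of finite type. Take $N\gg0$, and push forward to $\fS'$ the bundles $L^N$, $L^{N+1}$, and $L^N\otimes u^*\chi$ for generators $\chi$ of the character group of $G$. The stabilizers act faithfully on the direct sum, so $\fS'$ is a quotient stack \cite{EHKV}. As in \cite{EG}, there is a vector bundle over $\fS'$ containing an open algebraic space $S$ whose complement has arbitrarily large fiberwise codimension.

Put $M'=M\times_{\fS'}S$. In the relevant degrees, pullback to $M'$ is injective on $A_*$ and $H_*$ of $M$ and of every open substack of $M$. The morphism $M'\to M\times_\fS S$ is a base change of a section of the smooth morphism $M\times_\fS\fS'\to M$. Its Gysin map therefore takes $\vfc{M\times_\fS S}$ to the pullback of $\vfc M$. Both assertions follow.
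\end{proof}

When we use Lemma~\ref{lem:stack}, each irreducible component of $S$ is treated as a datum.

\subsection{Splitting the curve}

Let $(S,C,u)$ be a datum. After an alteration, $S$ is smooth, and the components, nodes and branches of the geometric generic fiber are defined over $\CC(S)$. These nodes extend to disjoint sections of the singular locus of $C\to S$. Normalizing along them gives families $C_v\to S$ with smooth generic fibers.

Let $I_v$ be the set of coordinates that vanish identically on $C_v$, and suppose every $I_v$ is complete. Then each $C_v$ gives a datum for $(Y_{I_v},D_{I_v})$, which is nondegenerate if $C_v$ has positive genus. Write $\cH_v$ for its space of lifts.

\begin{proposition}\label{prop:split}
Suppose that, for every $v$ of positive genus, the image of $M$ in $\cH_v$ lies in a good open subspace $M_v$. Then $M$ is good.
\end{proposition}

\begin{proof}
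Lifts of $u|_{C_v}$ to $Y$ are the same as lifts to $Y_{I_v}$ over $\cT_{I_v}$, with the same obstruction theory. By \eqref{eq:anchor} and Lemma~\ref{lem:functorial}(2), their virtual class is a virtual pullback of $\vfc{\cH_v}$.

The space $\cH(Y/\cT)$ is cut out of the fiber product over $S$ of these spaces of lifts by one copy of the diagonal
\[
\Delta:Y\to Y\times_\cT Y
\]
for each node. This is a regular embedding with normal bundle $T_{Y/\cT}$. The normalization sequence shows, as in the splitting axiom \cite{Beh97}, that gluing a node acts on virtual classes by $\Delta^!$. Hence $\vfc M$ is a virtual pullback of each $\vfc{\cH_v}$ separately. Since $S$ is smooth, it is also a virtual pullback of their exterior product. Irrational components occur only in the $C_v$ of positive genus, so (A) follows by taking the union of the thin subsets.

For (B), suppose two sections $x,y$ are joined by a chain of rational components in every fiber. Then
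\begin{equation}\label{eq:central}
\ev_x^*\sigma=\ev_y^*\sigma\quad\text{as forms on any smooth space $Q$ mapping to the space of lifts.}
\end{equation}
Indeed, this can be checked after a dominant generically finite base change, and every holomorphic form on $Q\times\PP^1$ is pulled back from $Q$. Resolving the components of a cycle, we see that $\ev_x^*\sigma$ and $\ev_y^*\sigma$ have the same cap product with every algebraic class.

If some $C_v$ has positive genus, use \eqref{eq:central} to move $x$ to a section of the nearest such $C_v$. Then (B) follows from (B) for $M_v$ by virtual pullback.

Otherwise all components of all fibers are rational, and the generic fiber has a nonseparating node. Let $C'$ be the normalization along this node alone, with branches $a$ and $b$. The virtual class of $C'$ is a combination of pushforwards of classes $[Q]$, with $Q$ smooth and proper over the space of lifts. As $C'$ is connected, \eqref{eq:central} gives $\ev_a^*\sigma=\ev_b^*\sigma$ on $Q$. Proposition~\ref{prop:diagonal} now gives $\ev_a^*\sigma\cap\Delta^![Q]=0$. Hence $\ev_a^*\sigma\cap\vfc M=0$, and \eqref{eq:central} lets us replace $a$ by $x$.
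\end{proof}

\subsection{Degenerating the target}

A \emph{degeneration} of a pair $(Y,D)$ is a smooth variety $\cY$ with a projective birational morphism $\cY\to Y\times\Aff^1$ satisfying two conditions:
\begin{itemize}
\item it is an isomorphism over $t\ne0$, where $t$ is the coordinate on $\Aff^1$;
\item the preimage of $(D\times\Aff^1)\cup(Y\times0)$ is a simple normal crossings divisor.
\end{itemize}
We list this divisor as the strict transforms of the $D_i\times\Aff^1$ together with the irreducible components of $\cY_0$. Its strata in $\cY_0$ are pairs. The \emph{main component} $Y'$ is the strict transform of $Y\times0$.

\begin{proposition}\label{prop:degenerate}
Let $L$ be a nef line bundle on $Y$. Let $M\subset\cH(Y/\cA^k)$ be an open subspace of finite type consisting of maps of $L$-degree at most $d$. Suppose that
\begin{enumerate}
\item every stratum in $\cY_0$ other than $Y'$ is a good pair;
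\item for every nondegenerate datum on $Y'$, every open subspace of finite type consisting of maps of $L$-degree at most $d$ is good.
\end{enumerate}
Then $M$ is good.
\end{proposition}

\begin{proof}
Let $k'$ be the number of listed divisors on $\cY$, and let $a_j$ be their multiplicities in the divisor of $t$. Let $G\subset\Gm^{k'}$ be the kernel of the character $\prod x_j^{a_j}$, and put $\cT=[\Aff^{k'}/G]$. The function $t$ lifts $\cY\to\cA^{k'}$ to a smooth morphism $\cY\to\cT$, whose relative tangent bundle is the logarithmic tangent bundle of $\cY$ over $\Aff^1$. There is a monomial morphism $\cT\to\cA^k\times\Aff^1$, which is an isomorphism over $t\ne0$. A set of indices is complete if it contains a component of $\cY_0$.

Let $\fB$ be the stack over $S\times\Aff^1$ of contractions $c:\widetilde C\to C_s$ together with a lift $\widetilde C\to\cT$ of $(uc,t)$. It contains $S\times\Gm$ as the open substack where $t\ne0$ and $c$ is an isomorphism. Let $\fS$ be the closure of this substack, and write its fiber over $t=0$ as a cycle $\sum m_i[\fS_i]$.

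Let $\widetilde M$ parametrize a point $f\in M$, a value of $t$, and a stable map
\[
\widetilde C\to C_s\times_Y\cY_t
\]
whose projection to $C_s$ is a contraction. We also require total degree zero against every component of $\cY_0$. The contraction condition is open and closed \cite[Lemma~3.6]{HW}. Some combination of the components of $\cY_0$ is ample over $Y\times\Aff^1$, so the degree is bounded and
\[
p:\widetilde M\to M\times\Aff^1
\]
is proper. It is an isomorphism over $t\neq0$. Moreover $\widetilde M$ is open in the stack over $\fB$ of lifts to $\cY$, so $\rho:\widetilde M\to\fB$ has a virtual pullback.

The class $p_*\rho^![\fS]$ restricts to $\vfc M\times[\Gm]$. Its Gysin restrictions to $t=0$ and $t=1$ agree, so
\[
\vfc M=\sum_i m_i\,p_*\rho^![\fS_i].
\]
Apply Lemma~\ref{lem:stack} to each $\fS_i$ to replace it by an algebraic space. After an alteration, a given section of $C$ lifts to $\widetilde C$. Since $t=0$, each component of the generic fiber of $\widetilde C$ lies in a complete stratum of $\cT$. Since $L$ is nef, each has $L$-degree at most $d$. Hypotheses (1) and (2) are therefore what Proposition~\ref{prop:split} requires.

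We obtain (A) for $\rho^![\fS_i]$, and (B) for the forms pulled back from $Y$. A contraction induces a bijection on irrational components, and images of thin subsets are thin. Both properties thus pass to $\vfc M$.
\end{proof}

\begin{corollary}\label{cor:blowup}
Suppose all pairs of dimension less than $\dim Y$ are good. Let $W\subsetneq Y$ be a smooth connected subvariety having normal crossings with $D$. If $\operatorname{Bl}_WY$, with the strict transform of $D$ and the exceptional divisor, is a good pair, then $(Y,D)$ is good.
\end{corollary}

\begin{proof}
Take $\cY=\operatorname{Bl}_{W\times0}(Y\times\Aff^1)$. The only stratum not covered by the hypotheses is $P=\PP(N_{W/Y}\oplus\OO)$. Equip $W$ with the restrictions of those $D_i$ that do not contain it. Locally on $W$, the pair $P$ is the product of the pair $W$ with a projective space carrying some coordinate hyperplanes. So Lemma~\ref{lem:functorial}(2) applies to $P\to W$. Thin subsets of $W$ have thin preimages in $P$, and holomorphic forms on $P$ come from $W$. Hence $P$ is good.
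\end{proof}

\section{Proof of the main theorems}\label{sec:proof}

\subsection{A dimension count}

\begin{proposition}\label{prop:count}
Let $(Z,D)$ be a pair such that $Z$ is not small, and fix a nondegenerate datum. Let $\cH_\beta\subset\cH(Z/\cA^k)$ consist of the maps of class $\beta$, where $K_Z\cdot\beta\ge0$. Then there is a closed subset $B\subset Z$ with $\dim B\le1$ such that $\vfc{\cH_\beta}$ is supported on maps with image in $B$.
\end{proposition}

\begin{proof}
Let $s=\dim Z$, and let $g\ge1$ be the genus of $C$. We may assume $\cH_\beta$ is nonempty.

Suppose first that $\beta=0$. We may replace $S$ by the open subspace where the $k$ line bundles on $C$ have degree zero on every component. They are trivial on the generic fiber by nondegeneracy, and hence on every fiber. So $u$ factors through $S$, and $\cH_0=S\times_{\cA^k}Z$. This space is smooth over $S$, with obstruction bundle $\EE^\vee\otimes T_Z(-\log D)$. Example~\ref{ex:constant} finishes this case.

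Now let $\beta\ne0$. Let $\fM(\cA^k)$ be the stack of prestable curves of genus $g$ with a map to $\cA^k$. Let $\fS\subset\fM(\cA^k)$ be the reduced closure of the image of the generic point of $S$. On the generic fiber of $C$, the map $u$ amounts to $k$ effective divisors. Their union has $\ell\le D\cdot\beta$ distinct points, so $\dim\fS\le3g-3+\ell$. Choose a resolution $\widetilde\fS\to\fS$, working in a sufficiently large open substack of finite type, and put
\[
\widetilde M=\Ms_{g,0}(Z,\beta)\times_{\fM(\cA^k)}\widetilde\fS .
\]
This is a Deligne--Mumford stack of finite type with a virtual class relative to $\widetilde\fS$.

We claim that $\vfc{\widetilde M}$ is supported on maps with image in a closed subset $B$ of dimension at most one. Its dimension is at most
\begin{equation}\label{eq:dimension}
3g-3+\ell+s(1-g)-(K_Z+D)\cdot\beta\ \le\ (3-s)(g-1)-K_Z\cdot\beta .
\end{equation}
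If $s\ge3$, this is at most zero, and the class is supported on finitely many stable maps.

If $s=2$, there is a nonzero $2$-form $\omega$ on $Z$. Kiem and Li \cite[\S6]{KL} associate to it the cosection
\[
H^1(C,f^*T_Z)\to H^1(C,\omega_C)=\CC
\]
given by contraction with $\omega(df,\cdot)$. They show that it kills the image of the deformations of $C$. Compose it with $H^1(f^*T_Z(-\log D))\to H^1(f^*T_Z)$. The result kills the image of the tangent space of $\widetilde\fS$, so it is a cosection of the absolute obstruction sheaf of $\widetilde M$. By Serre duality, it is surjective unless every nonconstant component maps into $B=D\cup\operatorname{div}\omega$. Cosection localization \cite[Theorem~1.1]{KL} proves the claim.

It remains to compare $\cH_\beta$ with $\widetilde M$. Let $S'\to S$ parametrize contractions $C_s\to\overline C$ through which $u$ factors. A contraction deforms uniquely with its source, and $u$ factors through it exactly when the line bundles have degree zero on the contracted components. So $S'\to S$ is \'etale. It is birational, because the generic fiber of $C$ has no nontrivial contraction. Stabilization identifies
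\[
\cH_\beta=\Ms_{g,0}(Z,\beta)\times_{\fM(\cA^k)}S',
\]
where $S'$ maps to $\fM(\cA^k)$ by $\overline C$. The obstruction theories agree, because $Rc_*\OO=\OO$. We may replace $S'$ by an open subspace of finite type containing the image of $\cH_\beta$.

The space $S'$ dominates $\fS$. So it has a resolution $S''\to S'$ with a lift $\gamma:S''\to\widetilde\fS$. Virtual pullbacks commute, so the virtual class over $S''$ is $\gamma^!\vfc{\widetilde M}$. By the pushforward formula \cite{HW}, this class pushes forward to $\vfc{\cH_\beta}$. Neither operation changes the images of the maps.
\end{proof}

\subsection{The induction}

We use weak toroidalization in the following form \cite[Theorem~2.1]{AK}, \cite[Theorem~1.1]{ADK}.

\begin{theorem}[Abramovich--Karu, Abramovich--Denef--Karu]\label{thm:toroidal}
Let $F\to Z$ be a surjective morphism of projective varieties with geometrically integral generic fiber, and let $F^\circ\subset F$ be a dense open subset. There are projective birational morphisms $F'\to F$ and $Z'\to Z$ from smooth varieties, and simple normal crossings divisors $D_{F'}$ and $D_{Z'}$, with the following properties. The induced map $(F',D_{F'})\to(Z',D_{Z'})$ is a toroidal morphism, and $F'\setminus D_{F'}$ maps isomorphically onto an open subset of $F^\circ$.
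\end{theorem}

The toroidal model need not be reachable by blowups with smooth centers, so Corollary~\ref{cor:blowup} is not enough. We reach it with a single degeneration. The other components of that degeneration have the same dimension as the original variety, but they carry a larger torus action. Accordingly, define the \emph{complexity} of a pair $(Y,D)$ to be the least transcendence degree of $\CC(Y)^\TT$, as $\TT$ ranges over the tori acting on $Y$ and preserving $D$.

\begin{theorem}\label{thm:good}
Every pair is good.
\end{theorem}

\begin{proof}
We induct on the dimension, and in fixed dimension on the complexity. Let $(Y,D)$ have complexity $c$, realized by a torus $\TT$ acting faithfully. By Remark~\ref{rmk:thin}, we may assume the MRC quotient of $Y$ is not small.

\medskip\noindent\textit{Step 1: The quotient by the torus.}
Choose a smooth projective model $F$ of $\CC(Y)^\TT$ whose MRC fibration is a morphism $F\to Z$. Functorial principalization \cite[Chapter~3]{Kol07} resolves $Y\dashrightarrow F$ by blowups with smooth invariant centers having normal crossings with the boundary. By Corollary~\ref{cor:blowup}, we may assume this map is a morphism $q:Y\to F$.

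The generic fiber of $q$ compactifies a $\TT$-torsor, which is trivial by Hilbert's Theorem~90. So there are a smooth projective toric variety $P$ and a dense open $F^\circ\subset F$ with
\[
q^{-1}(F^\circ)\simeq P\times F^\circ
\]
equivariantly. After shrinking $F^\circ$, the divisor $D$ restricts there to a union of toric divisors. In particular $Y\to Z$ is an RC fibration, so $Z$ is the MRC quotient of $Y$.

Fix a datum for $(Y,D)$ and an open subspace $M$ of finite type in its space of lifts. Let $L$ be an ample line bundle on $Z$, and let $d\ge1$ bound the $L$-degrees of the maps in $M$. Choose a rational number $0<\epsilon<1/d$. Since $K_Z$ is pseudoeffective, there is an effective $\QQ$-divisor
\[
N\sim_\QQ K_Z+\epsilon L .
\]
Shrink $F^\circ$ so that $F^\circ\to Z$ is smooth and its image avoids $N$.

\medskip\noindent\textit{Step 2: A toroidal model.}
Embed $Y$ equivariantly in a projective space with semi-invariant coordinates. Their ratios have the form $f_j\chi_j$, with $f_j\in\CC(F)^\times$ and $\chi_j$ a character of $\TT$. Shrink $F^\circ$ so that the $f_j$ are units on it. Apply Theorem~\ref{thm:toroidal}, and identify $U=F'\setminus D_{F'}$ with its image in $F^\circ$.

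Give $P\times F'$ the product toroidal structure. The functions $f_j\chi_j$ generate a monomial fractional ideal on it, which is invertible on $P\times U$. Principalize this ideal by a smooth projective toroidal modification $Y'\to P\times F'$ that is trivial over $U$ \cite{KKMS}. (This is the usual toroidal model of a variety with torus action; compare \cite{AH}.) We obtain morphisms
\[
Y\xleftarrow{\ \pi\ }Y'\xrightarrow{\ \varphi\ }Z' .
\]
Here $\pi$ is equivariant and is an isomorphism over $q^{-1}(U)$, and $\varphi$ is a toroidal RC fibration.

Let $D^v$ be the complement of $P\times U$ in $Y'$, and put $D'=D^v\cup\pi^{-1}(D)$. The divisor $D'$ is part of the toroidal boundary and contains $\varphi^{-1}(D_{Z'})$. Hence
\begin{equation}\label{eq:logsmooth}
T_{Y'}(-\log D')\to\varphi^*T_{Z'}(-\log D_{Z'})\quad\text{is surjective.}
\end{equation}

The set $U$ surjects onto $Z'\setminus D_{Z'}$, and it maps smoothly to $Z\setminus N$. So $Z'\to Z$ is \'etale on $Z'\setminus D_{Z'}$, and the image of this set avoids $N$. Consequently
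\begin{equation}\label{eq:positive}
K_{Z'}+\epsilon L\ \text{ is $\QQ$-linearly equivalent to an effective divisor supported on }D_{Z'}.
\end{equation}

\medskip\noindent\textit{Step 3: A degeneration with main component $Y'$.}
Since $Y$ is smooth, there is an effective $\pi$-exceptional divisor whose negative is $\pi$-ample. Its support is the exceptional locus, by the negativity lemma. Add the pullbacks of the divisorial components of $Y\setminus q^{-1}(U)$. This gives an effective divisor $E$ with support $D^v$ such that $-E$ is $\pi$-ample. After replacing $E$ by a multiple, $\pi$ is the blowup of the invariant ideal $J=\pi_*\OO(-E)$, and $J\OO_{Y'}=\OO(-E)$.

Blow up $Y\times\Aff^1$ along $(J,t)$. Let $\cY^\circ$ be the open subset where $J$ generates the exceptional ideal. By the universal property of the blowup, $\cY^\circ$ is the total space of the line bundle $\OO_{Y'}(-E)$. On it we have $t=ew$, where $e$ is the equation of $E$ and $w$ is the fiber coordinate. The zero section $Y'$ is the strict transform of $Y\times0$. The preimage of $(D\times\Aff^1)\cup(Y\times0)$ in $\cY^\circ$ is the union of the zero section and the preimage of $D'$, so it has simple normal crossings.

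Now resolve the total space, and then its ordered boundary, functorially. This does not change the locus where the space is smooth and the boundary has simple normal crossings \cite{Temkin}. The result is a degeneration $\cY$ of $(Y,D)$ with main component $(Y',D')$. The torus $\TT\times\Gm$ acts on $\cY$, with the second factor scaling $t$.

\medskip\noindent\textit{Step 4: The other components.}
Let $Y_a\ne Y'$ be a component of $\cY_0$. It maps into the zero locus of $J$, so it does not dominate $F$. Its valuation therefore restricts nontrivially to $\CC(F)$. The residue field $\kappa$ of this restriction has transcendence degree less than $c$.

Choose an invariant affine open subset of $\cY$ meeting $Y_a$ \cite{Sumihiro}. An invariant rational function on $Y_a$ is a ratio of two semi-invariant regular functions of the same weight on this affine chart. Both lift to semi-invariant functions on the chart of $\cY$. The ratio of the lifts lies in $\CC(\cY)^{\TT\times\Gm}=\CC(F)$. Hence $\CC(Y_a)^{\TT\times\Gm}\subset\kappa$, and $Y_a$ has complexity less than $c$.

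By induction, $Y_a$ is good. So are the strata of smaller dimension. This verifies hypothesis (1) of Proposition~\ref{prop:degenerate}.

\medskip\noindent\textit{Step 5: The main component.}
Consider a nondegenerate datum for $(Y',D')$, and an open subspace $M'$ of finite type consisting of maps of $L$-degree at most $d$. It induces a nondegenerate datum for $(Z',D_{Z'})$. Let $\beta$ be one of the finitely many classes in $Z'$ represented by points of $M'$.

By nondegeneracy, $\beta$ has nonnegative degree on each component of $D_{Z'}$. So \eqref{eq:positive} gives $K_{Z'}\cdot\beta\ge-\epsilon d>-1$, and therefore $K_{Z'}\cdot\beta\ge0$.

Combine Proposition~\ref{prop:count} with \eqref{eq:logsmooth} and Lemma~\ref{lem:functorial}(2). They show that $\vfc{M'}$ is supported on maps with image in $\varphi^{-1}(B)$, for some $B\subset Z'$ of dimension at most one. This set is thin, which proves (A). A holomorphic form on $Y'$ of degree at least two is pulled back from $Z'$, and its cohomology class vanishes on $B$. This proves (B).

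Hypothesis (2) of Proposition~\ref{prop:degenerate} thus holds, and $M$ is good.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:support} and~\ref{thm:forms}]
Regard $X$ as a pair with empty boundary. Apply Lemma~\ref{lem:stack} with $\fS$ the stack of prestable $n$-pointed curves of genus $g$ and $M=\Ms_{g,n}(X,\beta)$. The two theorems are then properties (A) and (B) of Theorem~\ref{thm:good}.
\end{proof}

\section{Applications}\label{sec:applications}

\subsection{Curves through a general point}

\begin{proof}[Proof of Theorem~\ref{thm:cover}]
Suppose the MRC quotient $Z$ is not small, so that $s=\dim Z\ge2$. Shrink $Z^\circ$ so that it is affine with trivial tangent bundle. Let $M=\Ms_{g,n}(X,\beta)$ with $g,n\ge1$, and let $M^\circ$ be the locus of maps with image in $X^\circ$. These are the maps into fibers of $X^\circ\to Z^\circ$, so $M^\circ$ is open and closed in $\ev_1^{-1}(X^\circ)$.

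As in Lemma~\ref{lem:functorial}(2), the virtual class of $M^\circ$ is a virtual pullback of the virtual class of constant maps to $Z^\circ$. The latter is divisible by $\lambda_g^s=0$.

Represent $\vfc M$ by a cycle in $M(T)$, using Theorem~\ref{thm:support}. Let $f\in M(T)$ have its first marking at a very general point of $X$, and consider the MRC fiber through that point. No irrational component of $f$ meets this fiber, by Lemma~\ref{lem:thin}. Every rational component that meets it lies in it. The curve is connected, so $f\in M^\circ$.

Thus every component of our cycle that dominates $X$ lies in $M^\circ$ over $X^\circ$. Choose a nonempty open $U\subset X^\circ$ avoiding the images of the other components. Then $\vfc M$ vanishes on $\ev_1^{-1}(U)$. Taking a point in $U$ gives the last assertion of the theorem.

Conversely, suppose $Z$ is small. It suffices to find a nonconstant map $f$ from a smooth curve of positive genus, and a point $x$ of the curve, such that the normal sheaf satisfies $H^1(N_f(-x))=0$. Near $(f,x)$ the moduli space is then smooth of the expected dimension, and $\ev_1$ is smooth. So the virtual class is nonzero over every nonempty open subset of $X$.

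If $Z$ is a point, compose a very free rational curve with a cover of $\PP^1$ of genus $g\geq1$ and degree at least $2g$.

Otherwise, resolve the MRC fibration to a morphism $X'\to Z$. Take $\Gamma=Z$ if $Z$ is a curve, and take a general $\Gamma$ as in Example~\ref{ex:surface} if $Z$ is a surface. In both cases $\Gamma$ has positive genus, and $H^1(N_{\Gamma/Z}(-x))=0$ for general $x$. The RC fibration $X'\times_Z\Gamma\to\Gamma$ has a section \cite{GHS}. Attaching very free vertical curves and smoothing \cite[IV.6]{Kol96} gives a section through a general point whose vertical normal bundle $N^v$ has $H^1(N^v(-x))=0$.

The normal bundle of this section in $X'$ is an extension of $N_{\Gamma/Z}$ by $N^v$. It maps to the normal sheaf in $X$ with cokernel of finite length. So the image of the section in $X$ has the required property.
\end{proof}

\subsection{Transcendental cohomology}

Let $T^p(X)\subset H^p(X,\QQ)$ be the smallest sub-Hodge structure whose complexification contains $H^{p,0}(X)$.

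\begin{corollary}\label{cor:transcendental}
Let $\gamma$ lie in the ideal of $H^*(X,\QQ)$ generated by the $T^p(X)$ with $p\ge2$. Then $\ev_i^*\gamma\cap\vfc{\Ms_{g,n}(X,\beta)}=0$ for all $g\ge1$. In particular, every Gromov--Witten class and descendant invariant of positive genus with an insertion of $\gamma$ vanishes.
\end{corollary}

\begin{proof}
Cap product with an algebraic class is a morphism of Hodge structures, up to a Tate twist. Its kernel in $H^*(X,\QQ)$ is therefore both an ideal and a sub-Hodge structure. Apply Theorem~\ref{thm:forms}.
\end{proof}

\subsection{Hodge integrals detect rational connectedness}

\begin{corollary}
Let $g\ge1$, and write $M=\Ms_{g,n}(X,\beta)$.
\begin{enumerate}
\item If some descendant invariant of genus $g$ with an insertion of $\lambda_g$ and an insertion of the point class is nonzero, then $X$ is rationally connected.
\item For every holomorphic $1$-form $\eta$ on $X$, we have $(\lambda_g\,\ev_i^*\eta)\cap\vfc M=0$.
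\end{enumerate}
\end{corollary}

\begin{proof}
Let $E$ be an elliptic curve. The moduli space of stable maps to $X\times E$ of class $(\beta,0)$ is $M\times E$, and its virtual class is $(-1)^g(\lambda_g\cap\vfc M)\times[E]$.

The MRC quotient of $X\times E$ is $Z\times E$. It is small only if $Z$ is a point, because a curve $Z$ has positive genus and then $p_g(Z\times E)>0$. So (1) follows from Theorem~\ref{thm:cover}. For (2), apply Theorem~\ref{thm:forms} to $\eta\wedge dz$.
\end{proof}

\begin{remark}
Our results have two limitations. They impose no condition on a rationally connected variety, which is itself thin. Also, the nonvanishing in Theorem~\ref{thm:cover} is a statement about the virtual cycle. We do not prove that it is always witnessed by a nonzero numerical invariant.
\end{remark}

\appendix

\section{Holomorphic forms and the diagonal}\label{sec:appendix}

We prove the vanishing used for loops in Proposition~\ref{prop:split}. The first lemma is a variant of Bott's vanishing argument for characteristic classes. The treatment of the normal cone is modeled on Behrend's proof that the cone of an almost closed $1$-form is Lagrangian \cite{Beh09}.

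\begin{lemma}\label{lem:euler}
Let $V$ be a smooth projective variety and $B=\bigcup B_i$ a simple normal crossings divisor. Let $U$ be a vector bundle of rank $r$ on $V$, and let
\[
\theta:U\to\Omega^1_V(\log B),\qquad\tau\in H^0(V,\Omega_V^{p-1}\otimes U).
\]
If the logarithmic $p$-form $\theta\wedge\tau$ has no poles, then $c_r(U)\cup[\theta\wedge\tau]=0$.
\end{lemma}

\begin{proof}
Choose a smooth connection on $U$ with $(0,1)$-part $\bar\partial$. Let $\nabla$ be its $(1,0)$-part and $R$ the $(1,1)$-part of its curvature. Then $\bar\partial R=0$ and $\bar\partial\nabla\tau=R\tau$, and $\det R$ represents a nonzero multiple of $c_r(U)$. The entries of $R$ commute, so the adjugate satisfies $\adj(R)R=\det R$.

Put $\Phi=\adj(R)\nabla\tau$, so that $\bar\partial\Phi=(\det R)\tau$. Let $\rho_i:U|_{B_i}\to\OO_{B_i}$ be the residue of $\theta$. The hypothesis says that $\rho_i(\tau|_{B_i})=0$. As currents,
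\[
\bar\partial(\theta\wedge\Phi)=\pm\det R\wedge\theta\wedge\tau\ \pm\ 2\pi\sqrt{-1}\sum_i(B_i\to V)_*\,\rho_i(\Phi|_{B_i}).
\]
By the Hodge decomposition, it suffices to show that each $\rho_i(\Phi|_{B_i})$ is $\bar\partial$-exact. Work on $B_i$ from now on, and drop the index. The form $\rho(\Phi)$ is $\bar\partial$-closed, because $\rho(\tau)=0$.

Its Dolbeault class does not depend on the connection. To see this, vary $\nabla$ in the direction of an endomorphism-valued $(1,0)$-form $A$, so that $R$ varies by $\bar\partial A$. Write $\adj'(A)$ and $\det'(A)$ for the directional derivatives at $R$. The variation of $\Phi$ is
\begin{align*}
\adj'(\bar\partial A)\nabla\tau+\adj(R)A\tau
&=\bar\partial\bigl(\adj'(A)\nabla\tau\bigr)+\bigl(\adj'(A)R+\adj(R)A\bigr)\tau\\
&=\bar\partial\bigl(\adj'(A)\nabla\tau\bigr)+{\det}'(A)\,\tau,
\end{align*}
and $\rho$ kills the last term.

Pullback along a birational morphism of smooth projective varieties is injective on Dolbeault cohomology. So we may assume that the generic kernel of $\rho$ extends to a subbundle $K\subset U$, and we may choose a connection preserving $K$. Then $\tau$ and $\nabla\tau$ take values in $K$. The adjugate $\adj(R)$ preserves $K$, being a polynomial in $R$. Hence $\rho(\Phi)=0$.
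\end{proof}

\begin{proposition}\label{prop:diagonal}
Let $Y\to\cT$ be a target, and let $\sigma$ be a closed holomorphic form on $Y$ of degree $p\ge1$. Let $Q$ be a smooth algebraic space of finite type with a morphism $(a,b):Q\to Y\times_\cT Y$ lying over a complete stratum of $\cT$. If $a^*\sigma=b^*\sigma$ as forms, then
\[
a^*\sigma\cap\Delta^![Q]=0
\]
in the homology of $Q_\Delta=Q\times_{Y\times_\cT Y}Y$.
\end{proposition}

\begin{proof}
Let $N=T_{Y/\cT}$, with its natural map $\alpha:N\to T_Y$. The total space of $N$ carries the $(p-1)$-form $\xi$ whose value at $w$ is the pullback of $\iota_{\alpha(w)}\sigma$. Let $W$ be a reduced irreducible component of the normal cone $C_{Q_\Delta/Q}\subset N|_{Q_\Delta}$. We first show that $\xi$ vanishes on $W$.

Choose local coordinates $(y,z)$ on $Y\times_\cT Y$ in which the diagonal is $z=0$. The difference of the two pullbacks of $\sigma$ restricts to zero on the diagonal, so it has the form
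\[
\sum_j z_j\mu_j+\sum_j dz_j\wedge\nu_j .
\]
On the deformation to the normal bundle we have $z=tw$. After division by $t$, this form has a logarithmic pole along $t=0$, with residue $\sum w_j\nu_j=\pm\xi$. It pulls back to zero on the deformation of $Q$ to the normal cone of $Q_\Delta$. Normalize that space, and take the residue along a divisor dominating $W$. The residue is a nonzero multiple of the pullback of $\xi$. Hence $\xi|_W=0$ at the generic point.

Let $V\subset Q_\Delta$ be the support of $W$. Let $Y_I$ be the smallest stratum containing $a(V)$. By \eqref{eq:anchor}, the bundle $\Omega^1_{Y_I}(\log D_I)$ is a subbundle of $N^\vee|_{Y_I}$. At a general point of $a(V)$, let $U\subset\Omega^1_{Y_I}(\log D_I)$ be spanned by the contractions of $\sigma|_{Y_I}$ with $p-1$ vectors tangent to $a(V)$. The vanishing of $\xi$ on $W$ says that $U$ annihilates the general fiber of $W\to V$.

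Choose a smooth projective variety $\overline V$, birational over the closure of $a(V)$, on which $U$ extends to a subbundle and the preimage $B$ of $D_I$ has simple normal crossings. Contraction with $\sigma$ gives a section $\tau$ of $\Omega^{p-1}_{\overline V}\otimes U$. Pullback of logarithmic forms gives a map $\theta:U\to\Omega^1_{\overline V}(\log B)$. We have $\theta\wedge\tau=\pm p\,\sigma|_{\overline V}$, which has no poles. Lemma~\ref{lem:euler} gives
\[
c_{\rm top}(U)\cup\sigma=0\quad\text{in }H^*(\overline V).
\]

Finally, take a proper birational morphism $\widetilde V\to V$ such that $\widetilde V$ maps to $\overline V$. The strict transform $\widetilde W$ of $W$ lies in the subbundle $U^\perp\subset N|_{\widetilde V}$, whose quotient is $U^\vee$. So
\[
0_N^![\widetilde W]=c_{\rm top}(U^\vee)\cap0^!_{U^\perp}[\widetilde W],
\]
and this class is annihilated by $\sigma$. Pushing forward and summing over $W$ with multiplicities gives the result.
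\end{proof}

\end{document}
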